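# Total reality in the enumeration of nodal hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n,d\ge 2$ there is a generic configuration of real points in $\mathbb P^n$ such that all $(n+1)(d-1)^n$ singular hypersurfaces of degree $d$ through it are real. This answers a question of Markwig, Markwig and Shustin and its extension by Sinichkin. We then show that asymptotically all $\delta$-nodal hypersurfaces through real points can be real, on every smooth real projective variety of dimension at least two with a real point. The estimate is uniform in $\delta$. We also prove that every such variety contains asymptotically maximal real hypersurfaces, which answers a question of Ancona.

## 1. Introduction

Throughout, $X$ is a smooth, geometrically irreducible projective variety over $\mathbb R$ of dimension $n\ge2$, with $X(\mathbb R)\neq\emptyset$. Let $L$ be an ample line bundle defined over $\mathbb R$. Put $\nu=c_1(L)^n$ and $N=\dim|L^d|$.

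A member of $|L^d|$ is *$\delta$-nodal* if its singular locus consists of exactly $\delta$ nodes (ordinary double points) and these points impose independent conditions on $|L^d|$. Independence is automatic if $d\gg\delta$, and also if $\delta=1$ and $L^d$ is very ample. The $\delta$-nodal members form a locally closed set which is empty or of pure dimension $N-\delta$. We compare two numbers.

* $S_\delta(d)$ is the number of complex $\delta$-nodal hypersurfaces through $N-\delta$ general complex points.
* $R_\delta(d)$ is the largest integer $R$ with the following property. Through each configuration in some nonempty Euclidean open subset of $X(\mathbb R)^{N-\delta}$ there pass at least $R$ real $\delta$-nodal hypersurfaces all of whose nodes are real.

Such open sets are Zariski dense, so $R_\delta(d)\le S_\delta(d)$. For $(X,L)=(\mathbb P^n,\mathcal O(1))$, the number $S_1(d)=(n+1)(d-1)^n$ is the degree of the discriminant [GKZ].

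### Previous results

Markwig, Markwig and Shustin classified singular tropical surfaces of maximal-dimensional geometric type [MMS1]. In [MMS2] they applied the classification to this question: *how many real singular surfaces can occur in a generic real pencil of surfaces of degree $d$ in $\mathbb P^3$?* Determining $R_\delta(d)$ is Question (R) of [MMSS] for $\mathbb P^3$, and Questions 1.1 and 1.2 of [Si] for $\mathbb P^n$. The best results I know of are the following.

* For $\mathbb P^2$, one has $R_1(d)=3(d-1)^2$. This is due to Kharlamov and to Bertrand; see [MMSS, §§2, 4].
* For $\mathbb P^3$ and fixed $\delta$, one has $R_\delta(d)\ge\frac1{\delta!}(\frac32d^3)^\delta+O(d^{3\delta-1})$ [MMS2, MMSS], whereas $S_\delta(d)\sim\frac1{\delta!}(4d^3)^\delta$. These papers also give bounds for other toric threefolds.
* For $n\geq3$, there are real pencils on $\mathbb P^n$ with at least $2(d-1)^n$ real singular members [MMSS, Lemma 2.2].
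* For $\mathbb P^n$, Sinichkin [Si] proved lower bounds with leading term $\alpha_nd^n$ for $\delta=1$, and $\frac1{\delta!}(\gamma_nd^n)^\delta$ for fixed $\delta$. His recursively defined constants are smaller than the complex value $n+1$. For example, $\alpha_3=5/2$.

### New results

The first theorem solves the problem for one node exactly. It is new for all $n\ge3$.

**Theorem A.** *Let $n,d\ge2$. There is a nonempty open set of configurations of $\binom{n+d}{n}-2$ points in $\mathbb{RP}^n$ for which all $(n+1)(d-1)^n$ singular hypersurfaces of degree $d$ through the points are real. The hypersurfaces of degree $d$ through such a configuration form a Lefschetz pencil. In particular, on $\mathbb P^n$,*
$$R_1(d)=S_1(d)=(n+1)(d-1)^n .$$

For general $X$, let $J^1(L^d)$ be the bundle of $1$-jets. It is an extension of $L^d$ by $\Omega_X\otimes L^d$, so
$$D_d:=\int_Xc_n(J^1(L^d))=(n+1)\nu d^n+O(d^{n-1}).$$
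On $\mathbb P^n$ we have $D_d=(n+1)(d-1)^n$.

**Theorem B.** *There is a constant $C=C(X,L)$ with the following property. Let $d,\delta$ be positive integers, put $\theta=(\delta/d^n)^{1/(n+1)}$, and suppose $C\theta<1$. Then*
$$(1-C\theta)^\delta\,\frac{D_d^{\,\delta}}{\delta!}\ \le\ R_\delta(d)\ \le\ S_\delta(d)\ \le\ \frac{D_d^{\,\delta}}{\delta!}.$$
*For one node, moreover, $R_1(d)=S_1(d)-O(d^{n-1})$.*

Thus $R_\delta(d)/S_\delta(d)\to1$ as $d\to\infty$ for every fixed $\delta$, and even for $\delta=o(d^{n/(n+2)})$. The constants $3/2$, $\alpha_n$ and $\gamma_n$ are all replaced by the optimal constant $n+1$, and no toric structure is needed. Throughout the range $\delta=o(d^n)$, both counts equal
$$\frac{\big((n+1+o(1))\,\nu d^n\big)^\delta}{\delta!}.$$
I do not know whether $R_\delta(d)=S_\delta(d)$ holds exactly for $\delta\ge2$ and large $d$.

The method also settles a topological existence problem. Write $b_i$ for Betti numbers with coefficients in $\mathbb Z/2$, and $b_*$ for their sum. A smooth real $Z\in|L^d|$ satisfies the Smith–Thom inequality
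$$b_*(Z(\mathbb R))\le b_*(Z(\mathbb C))=\nu d^n+O(d^{n-1}).$$
A sequence $Z_d\in|L^d|$ is *asymptotically maximal* if the ratio of the two sides tends to $1$. Such sequences were known to exist in projective spaces [IV], toric varieties [Be] and surfaces [GW1, Theorem 5]. For arbitrary $X$, Ancona [An] obtained $b_i(Z_d(\mathbb R))\ge\varepsilon d^n$ for some $\varepsilon>0$. He raised the question whether asymptotically maximal sequences always exist [An, §1.1].

**Theorem C.** *For every $(X,L)$ and all large $d$, there are smooth real hypersurfaces $Z_d\in|L^d|$ with*
$$b_*(Z_d(\mathbb R))=b_*(Z_d(\mathbb C))-O(d^{n-1}).$$

### Method and sources

We use no classification of tropical singularities. Theorem A is proved by adding one variable at a time and finding the critical points at two different scales. For Theorem B, we place many small copies of the resulting pencil in $X$. In the limit, once singular members have been chosen in $\delta$ of the copies, the remaining problem is linear, so its solution is real.

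Sums of univariate polynomials appear in Chmutov's construction [Ch] and in [MMSS, Lemma 2.2]. Inserting a rescaled polynomial at a point goes back to Viro [Vi]. Gayet–Welschinger [GW2] and Ancona [An] insert local models at many points by probabilistic methods. Specializing points to a complete intersection, as in Lemma 4.1, is a standard device for multipoint Seshadri constants.

## 2. Three standard facts

**(P) Persistence.** Suppose smooth maps $\Psi_s$ converge in $C^1$ to $\Psi_0$ near a zero of $\Psi_0$ at which it is a submersion. Then, for small $s$, the map $\Psi_s$ has a nearby zero at which it is a submersion. For a square system we call such a zero *simple*.

**(D) Density.** On a smooth, geometrically irreducible real variety, every nonempty Euclidean open set of real points is Zariski dense.

**(G) General points.** Let $\Sigma\subset|L^d|$ be constructible. If $\dim\Sigma\le r$, only finitely many members of $\Sigma$ pass through $r$ general points. If $\dim\Sigma<r$, none does. Indeed, the incidence variety in $\Sigma\times X^r$ has dimension at most $\dim\Sigma+r(n-1)$.

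## 3. Totally real pencils

Fix $d\ge2$ and set
$$p(y)=y(y-1)\cdots(y-d+1),\qquad H(y)=yp'(y)-d\,p(y).$$
The derivative $p'$ has $d-1$ simple real roots, and $p$ is nonzero at each of them.

The polynomial $H$ is nonzero, has degree at most $d-1$, and vanishes at $0$. Since $H=y^{d+1}(p/y^d)'$, Rolle's theorem gives a root of $H$ in each interval $(i,i+1)$ with $1\le i\le d-2$. So $H$ has exactly $d-1$ roots, all real and simple, and one of them is $0$.

**Proposition 3.1.** *For every $n\ge0$ there are $f,g\in\mathbb R[x_1,\dots,x_n]$ of degree at most $d$ with the following properties.*

(a) *The function $f/g$ has at least $(n+1)(d-1)^n$ nondegenerate critical points in $\{g\neq0\}\subset\mathbb R^n$.*

(b) *The function $f:\mathbb R^n\to\mathbb R$ has at least $(d-1)^n$ nondegenerate critical points, and $0$ is not a critical value.*

(c) *If $n\ge1$, then $f$ has a real zero. If $n\ge2$, then $f$ and $g$ have a common real zero at which their differentials are independent.*

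*Proof.* For $n=0$ take $f=g=1$. The single point of $\mathbb R^0$ counts as a nondegenerate critical point.

Suppose $f,g$ have been constructed in $n$ variables. If $n\ge1$, choose a real zero $x^0$ of $f$. By adding a small constant to $g$ and changing its sign if necessary, we may assume $g(x^0)<0$. This preserves (a) and (b). Define
$$F(x,y)=f(x)+Mp(y),\qquad G_s(x,y)=g(x)+s\,p(y/s^2).$$
We first choose $M$ large, and then $s>0$ small.

*Property (b).* The critical points of $F$ are the pairs consisting of a critical point of $f$ and a root of $p'$. At least $(d-1)^{n+1}$ of them are nondegenerate. The polynomial $f$ has finitely many critical values, and those of $p$ are nonzero. Hence $0$ is not a critical value of $F$ for large $M$.

*Property (a), first family.* Substitute $y=s^2u$. Since $p(0)=0$, on $\{g\ne0\}$ we have the analytic expansion
$$\varphi_s(x,u):=\frac{F(x,s^2u)}{G_s(x,s^2u)}=\frac{f(x)}{g(x)}-s\,\frac{f(x)p(u)}{g(x)^2}+O(s^2).$$
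Thus the system $(\nabla_x\varphi_s,\ s^{-1}\partial_u\varphi_s)=0$ converges, locally in $C^1$, to
$$\nabla(f/g)=0,\qquad -f(x)p'(u)/g(x)^2=0. \tag{1}$$

Let $x^*$ be one of the critical points in (a), and let $u^*$ be a root of $p'$. We have $f(x^*)\ne0$, since otherwise $\nabla f(x^*)=0$, contrary to (b). The Jacobian of (1) at $(x^*,u^*)$ is block diagonal, with invertible blocks $\operatorname{Hess}(f/g)$ and $-fp''/g^2$. By (P), we obtain $(n+1)(d-1)^{n+1}$ nondegenerate real critical points of $F/G_s$. Their $y$-coordinates tend to $0$ with $s$.

*Property (a), second family.* In the original coordinates, $s^{2d-1}G_s\to y^d$ coefficientwise. So, on $\{y\neq0\}$,
$$s^{1-2d}\,F/G_s\ \longrightarrow\ \psi(x,y)=\frac{f(x)+Mp(y)}{y^d}$$
locally with all derivatives. The critical points of $\psi$ are given by
$$\nabla f(x)=0,\qquad H(y)=d\cdot f(x)/M.$$

Take for $x$ one of the $(d-1)^n$ points in (b). For large $M$, the second equation has $d-1$ simple real roots. None of them is zero, because $H(0)=0$ and $f(x)\ne0$. At these points the Hessian of $\psi$ is block diagonal, with invertible blocks $y^{-d}\operatorname{Hess}f$ and $My^{-d-1}H'(y)$.

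By (P), we obtain $(d-1)^{n+1}$ nondegenerate real critical points of $F/G_s$. Their $y$-coordinates have nonzero limits, so they are distinct from those of the first family. The total is $(n+2)(d-1)^{n+1}$, as required.

*Property (c).* Since $p$ takes both signs, so does $F$ for large $M$. Hence $F$ has a real zero. If $n\ge1$, substitute $y=s^{2-1/d}w$. Then, coefficientwise,
$$(F,G_s)\longrightarrow\big(f(x),\ g(x)+w^d\big).$$
The limit vanishes at $\big(x^0,(-g(x^0))^{1/d}\big)$. It is a submersion there, since $\nabla f(x^0)\ne0$ and $w\neq0$. Now apply (P). ∎

In the plane we need more real base points. The next lemma is a variant of Kharlamov's construction [MMSS, Lemma 2.1], included for completeness. A *critical point of the pencil* spanned by two forms $F,G$ is a critical point of the map $(F:G)$ outside the base locus.

**Lemma 3.2.** *There is a real pencil of plane curves of degree $d$ with $d^2$ transverse real base points and $3(d-1)^2$ nondegenerate real critical points.*

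*Proof.* In homogeneous coordinates $(x:y:z)$, put
$$F_s=\prod_{i=0}^{d-1}(x-iz-si^2y),\qquad G_s=\prod_{i=0}^{d-1}(y-iz-si^2x).$$
For $s=0$ and $z=1$, the quotient is $p(x)/p(y)$. There are $d^2$ transverse real base points. There are also $(d-1)^2$ nondegenerate real critical points, given by $p'(x)=p'(y)=0$. All of these persist for small $s$.

Near $(0:1:0)$, put $(x:y:z)=(su:1:sw)$. Then
$$s^{-d}F_s/G_s\longrightarrow Q(u,w)=\prod_{i=0}^{d-1}(u-iw-i^2).$$
No two of these $d$ lines are parallel, and no three are concurrent. Their $\binom d2$ intersection points are nondegenerate critical points of $Q$. Each of the $\binom{d-1}2$ bounded chambers contains a maximum of $|Q|$, which is nondegenerate because $\log|Q|$ has negative definite Hessian. This gives $(d-1)^2$ critical points near $(0:1:0)$. By symmetry there are as many near $(1:0:0)$. ∎

**Proof of Theorem A.** A pencil is *Lefschetz* if its generators meet transversally and each singular member has a single singular point, which is a node. Lefschetz pencils of degree $d$ form a nonempty Zariski open set. Each has exactly $(n+1)(d-1)^n$ singular members, and their nodes are its critical points [Ka, GKZ].

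Take the pencil of Lemma 3.2 if $n=2$, and the homogenized pencil of Proposition 3.1 if $n\ge3$. By (P) and (D), we can perturb it to a real Lefschetz pencil $\langle F,G\rangle$ while keeping the real critical points and transverse real base points found above. All its critical points are then real. Hence so are all its singular members.

The base locus $B$ is a smooth complete intersection, so its homogeneous ideal is $(F,G)$. The set $B(\mathbb R)$ is Zariski dense in $B$. For $n=2$ this holds because all points of $B$ are real. For $n\ge3$ it follows from (D), since $B$ is connected and has a real point.

Consequently the real forms of degree $d$ vanishing on $B(\mathbb R)$ are exactly the elements of $\langle F,G\rangle$. We can therefore choose $\binom{n+d}n-2$ points of $B(\mathbb R)$ that impose independent conditions and cut out this pencil. Nearby real configurations cut out nearby pencils. These are again Lefschetz, with all critical points real. ∎

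## 4. Placing many polynomials in one section

A line bundle *separates $k$-jets* at distinct points $a_1,\dots,a_K$ if its global sections realize arbitrary $k$-jets at these points simultaneously. Fix an integer $c\ge1$ such that $L^j$ is very ample and has no higher cohomology for all $j\ge c$.

**Lemma 4.1.** *Let $m\ge c$, $k\ge0$ and $d\ge m(k+n)+c$. Then $L^d$ separates $k$-jets at some $K=\nu m^n$ distinct real points of $X$.*

*Proof.* Separating $k$-jets is a Zariski open condition on $K$-tuples of distinct points. By (D), it suffices to find one complex $K$-tuple satisfying it. Note that at a real tuple the jet map is defined over $\mathbb R$, so it is surjective over $\mathbb R$ if it is surjective over $\mathbb C$.

Choose sections $t_1,\dots,t_n$ of $L^m$ meeting transversally in a set $A$ of $K$ points. Choose a further section $t_0$ vanishing nowhere on $A$. Put $\ell=d-mk$, so that $\ell\ge mn+c$.

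The Koszul resolution of $\mathcal I_A\otimes L^\ell$ consists of sums of the bundles $L^{\ell-im}$ with $1\le i\le n$. These have no higher cohomology, so $H^1(\mathcal I_A\otimes L^\ell)=0$. Thus for each $a\in A$ there is a section $\tau_a$ of $L^\ell$ that is nonzero at $a$ and vanishes on $A\setminus\{a\}$.

The functions $t_i/t_0$ are local coordinates at every point of $A$. Hence the sections
$$\tau_a\,t_0^{\,k-|\beta|}\,t_1^{\beta_1}\cdots t_n^{\beta_n}\in H^0(L^d),\qquad a\in A,\quad|\beta|\le k,$$
give a basis of the space of $k$-jets along $A$. Indeed, when they are ordered by $|\beta|$, their matrix of jets is triangular with nonzero diagonal. ∎

Suppose now that $L^d$ separates $k$-jets at real points $a_1,\dots,a_K$. Choose disjoint real analytic charts centred at these points, and real trivializations of $L^d$ on them. Write $\sigma^{(j)}(x)$ for a section $\sigma$ read in the $j$-th chart.

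Let $V$ be the space of real sections of $L^d$. Let $\mathcal P_k$ be the space of real polynomials of degree at most $k$ in $n$ variables. The jet map $V\to\mathcal P_k^K$ is surjective. Let $V_0$ be its kernel, and let $\iota$ be a linear right inverse.

For $P\in\mathcal P_k$, put $P^{[s]}(x)=s^kP(x/s)$. This is a polynomial in $s$, and $P^{[0]}$ is the homogeneous part of $P$ of degree $k$. On $E=V_0\oplus\mathcal P_k^K$ define
$$\Phi_s:E\to V,\qquad \Phi_s(\sigma_0,P_1,\dots,P_K)=\sigma_0+\iota\big(P_1^{[s]},\dots,P_K^{[s]}\big).$$
The map $\Phi_s$ depends polynomially on $s$ and is an isomorphism for $s\ne0$.

For $\xi=(\sigma_0,P_1,\dots,P_K)$, the difference $\Phi_s(\xi)^{(j)}-P_j^{[s]}$ vanishes to order at least $k+1$ at the origin. Therefore
$$s^{-k}\,\Phi_s(\xi)^{(j)}(sx)=P_j(x)+s\,\rho_j(\xi,s,x). \tag{2}$$
Here $\rho_j$ is linear in $\xi$. It is analytic in $(s,x)$ for $x$ in any given ball and $s$ in a sufficiently small neighbourhood of $0$.

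## 5. Many nodes

**Proposition 5.1.** *Let $m\ge c$, $k\ge2$ and $d\ge m(k+n)+3c$. Put $K=\nu m^n$. Then, for $1\le\delta\le K$,*
$$R_\delta(d)\ \ge\ \binom K\delta\,\big((n+1)(k-1)^n\big)^\delta .$$

*Proof.* By Lemma 4.1, choose real points $a_1,\dots,a_K$ at which $L^{d-2c}$ separates $k$-jets. Multiplication by a section of $L^{2c}$ that is nonzero at these points shows that $L^d$ separates $k$-jets there too. We use the notation of Section 4 and put $e=\dim\mathcal P_k$.

**Step 1. The local pencil.** Take a pencil of degree $k$ from Theorem A, cut out by real points $b_1,\dots,b_{e-2}$. Its smooth members are irreducible, so only finitely many hyperplanes are components of members. Choose a real hyperplane at infinity that is none of these and that avoids the $b_i$ and the nodes.

We obtain a two-dimensional space
$$\Pi=\{P\in\mathcal P_k:\ P(b_1)=\dots=P(b_{e-2})=0\}$$
on which $P\mapsto P^{[0]}$ is injective. Up to scalars, $\Pi$ contains $(n+1)(k-1)^n$ polynomials with a node in $\mathbb R^n$. None of these nodes is a common zero of $\Pi$.

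A *datum* $\alpha$ consists of a subset $I\subset\{1,\dots,K\}$ of size $\delta$ and, for each $j\in I$, one of these singular members $\mathbb Rf_j\subset\Pi$. Denote the node of $f_j$ by $\zeta_j$. The number of data is the asserted lower bound.

**Step 2. The configuration.** Put $U=V_0\oplus\Pi^K\subset E$ and $r=\dim U-\delta-1$. By Step 1, $\Phi_0$ is injective on $U$. For a datum $\alpha$ and $j\in I$, set
$$U_\alpha=\{\xi\in U:\ P_i\in\mathbb Rf_i\text{ for all }i\in I\},\qquad U_{\alpha,j}=\{\xi\in U_\alpha:\ P_j=0\}.$$
These spaces have dimensions $r+1$ and $r$.

In an $r$-dimensional space of sections, no nonzero section vanishes at $r$ general points. There are only finitely many spaces $\Phi_0(U_{\alpha,j})$. By (D), we can choose $q_1,\dots,q_r\in X(\mathbb R)$ such that evaluation at these points is injective on all of them. It follows that, for every $\alpha$, the equations
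$$\Phi_0(\xi)(q_1)=\dots=\Phi_0(\xi)(q_r)=0$$
cut out a line $\mathbb R\xi_\alpha$ in $U_\alpha$. Moreover, for each $j\in I$, the component $P_j$ of $\xi_\alpha$ is a **nonzero** multiple of $f_j$.

For small $s>0$, let $w(s)$ be the configuration consisting of $q_1,\dots,q_r$ and the points $sb_1,\dots,sb_{e-2}$ in each of the $K$ charts. It does not depend on $\alpha$. Since $\dim U=N+1-K(e-2)$, it has exactly $N-\delta$ points.

**Step 3. Each datum gives a simple real solution.** Fix $\alpha$. We require $\Phi_s(\xi)$ to vanish on $w(s)$ and, for each $j\in I$, to be singular at a point $sz_j$ of the $j$-th chart. This is a square system of $N+n\delta$ equations in
$$([\xi],(z_j)_{j\in I})\in\mathbb P(E)\times(\mathbb R^n)^\delta.$$
After rescaling the equations as in (2), the system extends analytically to $s=0$. There it reads
$$\begin{aligned}
P_j(b_i)&=0 &&(1\le j\le K,\ 1\le i\le e-2),\\
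\Phi_0(\xi)(q_l)&=0 &&(1\le l\le r),\\
P_j(z_j)=0,\quad\nabla P_j(z_j)&=0 &&(j\in I).
\end{aligned}\tag{3}$$

The point $([\xi_\alpha],(\zeta_j))$ solves (3). We claim that it is a simple solution. Let $(\dot\xi,(\dot z_j))$ satisfy the linearized equations.

* The first line gives $\dot\xi\in U$.
* Since $\nabla P_j(\zeta_j)=0$, the equation $P_j(z_j)=0$ linearizes to $\dot P_j(\zeta_j)=0$. As $\zeta_j$ is not a common zero of $\Pi$, this forces $\dot P_j\in\mathbb Rf_j$. So $\dot\xi\in U_\alpha$.
* The second line now gives $\dot\xi\in\mathbb R\xi_\alpha$, which represents the zero tangent vector of $\mathbb P(E)$.
* The remaining equations become $\operatorname{Hess}P_j(\zeta_j)\,\dot z_j=0$. Since $P_j$ is a nonzero multiple of $f_j$, they give $\dot z_j=0$.

This proves the claim. By (P), all these solutions persist as simple real solutions for small $s>0$. The prescribed singular points remain nodes. Different data give different sets of prescribed nodes, because different singular members of $\Pi$ have different nodes.

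Let $\Omega\subset X^\delta$ be the Zariski open set of tuples of distinct points at which $L^{d-2c}$ separates $1$-jets. It contains $(a_j)_{j\in I}$, so it contains our tuples of nodes for small $s$. Fix such an $s$. Applying (P) again, all these conclusions hold for every real configuration in some neighbourhood $W$ of $w(s)$.

**Step 4. There are no further singular points.** Let $z\in\Omega$, and let $x\in X(\mathbb C)$ be a further point. Choose a section $\mu$ of $L^c$ that vanishes at $x$ and at no point of $z$. The sections in $\mu^2H^0(L^{d-2c})$ realize arbitrary $1$-jets at $z$ and have zero $1$-jet at $x$. Since $L^d$ is very ample, it follows that $L^d$ separates $1$-jets at $z\cup\{x\}$.

Hence the hypersurfaces that are singular at some $z\in\Omega$ and at a further point form a constructible set of dimension at most
$$n(\delta+1)+N-(n+1)(\delta+1)=N-\delta-1.$$
By (G) and (D), there is a nonempty open subset of $W$ through whose configurations no such hypersurface passes. For these configurations, each solution from Step 3 has exactly $\delta$ singular points. They are real nodes, and they impose independent conditions. The solutions have distinct singular loci, so they are distinct hypersurfaces. ∎

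The matching upper bound is a standard Chern class estimate.

**Lemma 5.2.** *If $L^d$ is very ample and $1\le\delta\le N$, then $S_\delta(d)\le D_d^{\,\delta}/\delta!$.*

*Proof.* We work over $\mathbb C$. The hypersurfaces through $N-\delta$ general points form a projective space $\Lambda\cong\mathbb P^\delta$. On $\Lambda\times X^\delta$, consider the bundle
$$\mathcal E=\bigoplus_{j=1}^\delta\mathcal O_\Lambda(1)\otimes\mathrm{pr}_j^*J^1(L^d).$$
It is globally generated, and its rank $(n+1)\delta$ equals the dimension of the base. Taking $1$-jets at the $\delta$ points defines a section of $\mathcal E$.

Each $\delta$-nodal member of $\Lambda$ gives $\delta!$ zeros of this section, one for each ordering of its nodes. These zeros are isolated. Indeed, nearby zeros also come from $\delta$-nodal members of $\Lambda$, and by (G) there are only finitely many such members.

An isolated zero of a square holomorphic system has positive local degree, so it survives every small perturbation. A general section of $\mathcal E$ has exactly $\int c_{\rm top}(\mathcal E)$ zeros. Therefore $\delta!\,S_\delta(d)\le\int c_{\rm top}(\mathcal E)$.

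Put $h=c_1(\mathcal O_\Lambda(1))$. The top Chern class of the $j$-th summand is $h\cdot\mathrm{pr}_j^*c_n(J^1(L^d))$ plus terms divisible by $h^2$. Since $h^{\delta+1}=0$, we get $\int c_{\rm top}(\mathcal E)=D_d^{\,\delta}$. ∎

**Proof of Theorem B.** By enlarging $C$, we may assume that $\theta$ is as small as we wish. Since $\theta\ge1/d$, the degree $d$ is then large. So is $\theta d=(\delta d)^{1/(n+1)}$. Put
$$m=\lceil\theta d\rceil,\qquad k=\left\lfloor\frac{d-3c}m\right\rfloor-n,\qquad K=\nu m^n .$$
Then $c\le m\le2\theta d$ and $d\ge m(k+n)+3c$. Moreover,
$$\frac\delta K\le\frac{\theta^{n+1}d^n}{(\theta d)^n}=\theta,\qquad m(k-1)\ge d-3c-(n+2)m\ge d\big(1-(3c+2n+4)\theta\big).$$
In particular, $\delta\le K$ and $k\ge2$. Using $\binom K\delta\ge(K-\delta)^\delta/\delta!$ in Proposition 5.1, we obtain
$$\delta!\,R_\delta(d)\ \ge\ \Big[(1-\theta)(n+1)\,\nu\,\big(m(k-1)\big)^n\Big]^\delta .$$
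Since $D_d=(n+1)\nu d^n(1+O(1/d))$ and $1/d\le\theta$, the bracket is at least $(1-C\theta)D_d$ for a suitable $C=C(X,L)$. Lemma 5.2 gives the upper bound.

For $\delta=1$, take instead $m=c$, with $k$ given by the same formula. Proposition 5.1 then gives
$$R_1(d)\ge(n+1)\nu\,\big(c(k-1)\big)^n=D_d-O(d^{n-1}).$$
Together with $R_1(d)\le S_1(d)\le D_d$, this proves the last assertion. ∎

## 6. Asymptotically maximal hypersurfaces

We prove a stronger statement, which transfers each Betti number from $\mathbb P^n$ to $X$.

**Proposition 6.1.** *There is a constant $C_n$, depending only on $n$, with the following property. Let $Y\subset\mathbb P^n$ be a smooth real hypersurface of degree $k$, and let $d\ge c(k+n+1)$. Then there is a smooth real $Z\in|L^d|$ such that, for every $i$,*
$$b_i(Z(\mathbb R))\ \ge\ \nu c^n\big(b_i(Y(\mathbb R))-C_nk^{n-1}\big).$$

*Proof.* For an $(n-1)$-manifold $T$ without boundary, let $\operatorname{rk}_i(T)$ be the rank of the intersection pairing
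$$H_i(T;\mathbb Z/2)\times H_{n-1-i}(T;\mathbb Z/2)\to\mathbb Z/2.$$
This rank is additive under disjoint unions, and it does not increase on passing to an open subset. For compact $T$ it equals $b_i(T)$, by Poincaré duality.

Choose a real hyperplane at infinity transverse to $Y$, and let $P\in\mathcal P_k$ be an affine equation of $Y$. Put $T=Y(\mathbb R)$. Let $T_\infty$ be its part at infinity, and let $T^\circ=T\setminus T_\infty$. The Smith–Thom inequality for the hyperplane section of $Y$ gives $b_*(T_\infty)=O(k^{n-1})$, with a constant depending only on $n$.

By the Thom isomorphism, $H_i(T,T^\circ)\cong H_{i-1}(T_\infty)$. So, in every degree, the image of $H_i(T^\circ)\to H_i(T)$ has codimension at most $b_*(T_\infty)$. Hence
$$\operatorname{rk}_i(T^\circ)\ \ge\ b_i(T)-2b_*(T_\infty)\ \ge\ b_i(T)-C_nk^{n-1}.$$
Choose an open ball $O\subset\mathbb R^n$ that contains cycles generating $H_*(T^\circ)$ and whose boundary is transverse to $T^\circ$. Then $\operatorname{rk}_i(T^\circ\cap O)=\operatorname{rk}_i(T^\circ)$.

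Apply Lemma 4.1 with $m=c$ and $K=\nu c^n$, and consider the section
$$\sigma_s=\Phi_s(0,P,\dots,P).$$
By (2), in each of the $K$ charts, $s^{-k}\sigma_s^{(j)}(sx)$ converges to $P$ in $C^1(\overline O)$. By stability of transverse zero sets, for small $s>0$ the real zero set of $\sigma_s$ in each of the $K$ disjoint balls $sO$ is diffeomorphic to $T^\circ\cap O$. This remains true after a small real perturbation of $\sigma_s$.

By Bertini's theorem and (D), we can choose the perturbation so that it defines a smooth hypersurface $Z$. Then $Z(\mathbb R)$ contains $K$ disjoint open copies of $T^\circ\cap O$. Therefore
$$b_i(Z(\mathbb R))=\operatorname{rk}_i(Z(\mathbb R))\ \ge\ K\operatorname{rk}_i(T^\circ),$$
which proves the proposition. ∎

**Proof of Theorem C.** Itenberg and Viro [IV] constructed, for each $n$, smooth real hypersurfaces $Y_k\subset\mathbb P^n$ of degree $k$ with $b_*(Y_k(\mathbb R))=k^n+O(k^{n-1})$. Apply Proposition 6.1 to $Y_k$ with $k=\lfloor d/c\rfloor-n-1$, and sum over $0\le i\le n-1$. This gives
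$$b_*(Z_d(\mathbb R))\ge\nu d^n-O(d^{n-1}).$$
The Smith–Thom inequality and the formula $b_*(Z_d(\mathbb C))=\nu d^n+O(d^{n-1})$ (see [An, §1.1]) finish the proof. ∎
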